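\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfc}{\mathbf{c}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\htop}{h_{\mathrm{top}}}

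\begin{document}

\title[Orbit closures of fractional dimension]{Orbit closures of fractional dimension for commuting toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Meiri and Peres proved that a closed subset of a torus has integer Hausdorff dimension if it is invariant under two diagonal endomorphisms with coprime corresponding entries. We show that this fails for general commuting endomorphisms, even for orbit closures of recurrent points. For every $r\geq2$ there is an Anosov $\bZ^r$-action by toral automorphisms, without rank one factors, whose orbit closures take every dimension in an interval. The same happens for a pair of commuting expanding matrices with coprime determinants. For multiplication by $2$ and $3$ on a torus of large dimension, we obtain orbit closures that are not countable unions of points and translates of subtori. In the other direction, integrality holds for all powers of a Cartan action.
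\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Background}

Furstenberg \cite{F67} proved that no infinite proper closed subset of the circle is invariant under multiplication by two multiplicatively independent integers. Berend \cite{B83} determined the commutative semigroups of toral endomorphisms that have the same property. All of them act irreducibly. For reducible actions much less is known about closed invariant sets, a gap to which Einsiedler and Lindenstrauss draw attention in \cite[\S1.1]{EL22}. The following constraint does survive.

\begin{theorem}[Meiri--Peres \cite{MP99}]\label{MP}
Let $A=\diag(a_1,\dots,a_D)$ and $B=\diag(b_1,\dots,b_D)$, where $a_i,b_i\geq2$ are coprime integers for each $i$. Then every non-empty closed subset of $\bT^D$ that is mapped into itself by $A$ and by $B$ has integer Hausdorff dimension.
\end{theorem}

This leaves open whether integrality is a general feature of higher rank actions. One must of course exclude rank one (that is, virtually cyclic) algebraic factors, from which Cantor sets can be pulled back.

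\begin{question}\label{Q}
Suppose a commutative semigroup acts on a torus by endomorphisms, without rank one factors. Does every closed invariant set, or at least every orbit closure, have integer Hausdorff dimension?
\end{question}

Orbit closures of such actions need not be algebraic. Examples are due to Furstenberg and Weiss (reported in \cite{MP99}), to Maucourant \cite{Mau10}, and to Lindenstrauss and Wang \cite{LW12}. In all of them, however, the orbit accumulates only on finitely many translates of proper subtori. They are thus consistent with a simple picture, in which an orbit closure is the orbit itself together with finitely many algebraic pieces. Lindenstrauss and Wang also proved that for the square of a Cartan action of rank at least $3$, every orbit closure is algebraic.

We show that the answer to Question \ref{Q} is negative in every rank, and that the simple picture is false already for multiplication by $2$ and $3$. We also give a positive answer for all powers of Cartan actions. To state the results we first describe the actions involved.

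\subsection{Actions attached to number fields}\label{blocks}

Fix $r\geq2$ and let $\bN=\{0,1,2,\dots\}$. Let $K$ be a number field of degree $d$, and let $\zeta_1,\dots,\zeta_r\in\cO_K$ be non-zero and multiplicatively independent. For $\bfn\in\bZ^r$ put $\zeta^\bfn=\zeta_1^{n_1}\cdots\zeta_r^{n_r}$. Multiplication by $\zeta^\bfn$ defines an action of $\bN^r$ on
\[
T=K_\infty/\cO_K\cong\bT^d,\qquad K_\infty=K\otimes_\bQ\bR .
\]

We pass to an invertible extension; the facts used here can be found in \cite{We74}. For a place $v$, let $|\cdot|_v$ be the absolute value extending the usual real or $p$-adic one on $\bQ$, and let $d_v$ be the local degree. Let $S$ consist of the archimedean places and the finite places dividing $\zeta_1\cdots\zeta_r$. The ring $\cO_S$ of $S$-integers is a cocompact lattice in $K_S=\prod_{v\in S}K_v$, and $\bZ^r$ acts by multiplication on
\[
X=K_S/\cO_S .
\]
We call $X$, with this action, a {\bf block}. By strong approximation,
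\[
X=\Big(K_\infty\times\prod_{v\in S,\ v\nmid\infty}\cO_v\Big)\Big/\cO_K .
\]
The first coordinate therefore gives a surjective homomorphism $\pi:X\to T$. It is $\bN^r$-equivariant, and it kills $\cO_v$ for each finite $v\in S$. If all the $\zeta_i$ are units, then $X=T$. If moreover they generate a subgroup of finite index in $\cO_K^\times$, the action is called {\bf Cartan}.

The Lyapunov functionals are the linear forms $\lambda_v$ on $\bR^r$, $v\in S$, with $\lambda_v(\bfn)=\log|\zeta^\bfn|_v$. The product formula reads
\begin{equation}\label{product}
\sum_{v\in S}d_v\lambda_v=0 .
\end{equation}
The logarithmic embedding of the $S$-units has finite kernel and discrete image, so the $\lambda_v$ have no common zero other than $0$. Together with \eqref{product}, this gives $\kappa>0$ such that
\begin{equation}\label{kappa}
\min_{v\in S}\lambda_v(p)\leq-\kappa|p|,\qquad \max_{v\in S}\lambda_v(p)\geq\kappa|p|,\qquad\forall p\in\bR^r .
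\end{equation}

\begin{remark}\label{norankone}
For $\bfn\neq0$, no conjugate of $\zeta^\bfn$ is a root of unity. Hence in a product of blocks every non-zero $\bfn$ acts ergodically, and there is no rank one factor, even after passing to a subgroup of finite index.
\end{remark}

\subsection{Notations}

For $u\in K_S$ let $|u|=\max_v|u_v|_v$. For $x\in X$ let $\|x\|$ be the least norm of a lift of $x$, and define $\|\cdot\|$ on $T$ in the same way. Since $\|\pi(x)\|\leq\|x\|$ whenever $\|x\|<1$, the map $\pi$ is Lipschitz. An element of $K_v$ is identified with its image in $X$.

A product of blocks $\bfX=X_1\times\dots\times X_m$ carries the maximum norm and the product action, which we write $\zeta^\bfn.x$ even when the blocks are different. It has a projection $\pi$ onto the torus $\bfT=T_1\times\dots\times T_m$. We put
\[
Z=\{x\in\bfX: x_i=0\text{ for some }i\},\qquad \delta(x)=\dist(x,Z)=\min_i\|x_i\| .
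\]
Thus $\pi(Z)$ is a union of $m$ coordinate subtori of $\bfT$.

A point $x$ of $\bfX$ or $\bfT$ is {\bf recurrent} if $\zeta^{\bfn_j}.x\to x$ for a sequence $\bfn_j\in\bN^r$ all of whose coordinates tend to infinity. If $x\in\bfX$ is recurrent, then $\zeta^\bfn.x=\lim\zeta^{\bfn+\bfn_j}.x$ for every $\bfn\in\bZ^r$. So its orbits under $\bN^r$ and $\bZ^r$ have the same closure.

Hausdorff dimension is denoted by $\dim$. We use two standard facts \cite[Chapter 8]{Mat95}. First, $\dim(C\times Q)=\dim C+k$ if $Q$ is a cube or torus of dimension $k$. Second, a non-empty compact subset $C$ of $\bR^k$ or $\bT^k$ has non-empty compact subsets of every dimension in $[0,\dim C]$.

\subsection{The main results}

\begin{theorem}\label{anosov}
Let $r\geq2$ and let $d\geq r+2$ be a prime. There are a multiple $D$ of $d$ and a $\bZ^r$-action on $\bT^D$ by automorphisms such that:
\begin{enumerate}
\item the action contains a hyperbolic element, and it is a product of actions on $\bT^d$, on each of which every non-zero $\bfn$ acts irreducibly and ergodically;
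\item for every real $s\in[D-d,\,D-r-1]$ there is a recurrent point whose orbit closure has Hausdorff dimension $s$.
\end{enumerate}
\end{theorem}

By (1), a proper subtorus invariant under a subgroup of finite index has dimension at most $D-d$. So for $s>D-d$ these orbit closures have larger dimension than any such subtorus.

The maps in Theorem \ref{MP} are expanding, and their eigenvalues are coprime. Both properties can be kept. What matters is that the matrices are diagonal.

\begin{theorem}\label{expanding}
There are commuting expanding matrices $A,B\in M_D(\bZ)$ and an interval $J$ of length one such that:
\begin{enumerate}
\item $A$ and $B$ are diagonalizable over $\mathbb C$, their determinants are coprime, and the action they generate has no rank one factor;
\item for every $s\in J$ there is a recurrent point $y\in\bT^D$ such that the closure of $\{A^mB^ny:m,n\in\bN\}$ has Hausdorff dimension $s$.
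\end{enumerate}
\end{theorem}

Even where Theorem \ref{MP} applies, it has no local version.

\begin{theorem}\label{local}
Let $T$ be the torus of any block, and let $d=\dim T$. There are integers $k,N\geq1$ with the following property. For every $\sigma\in[0,d]$ there is a recurrent point of $T^k$ whose orbit closure $Y$ under the diagonal action satisfies
\[
\dim\{y\in Y: y_i\neq0\text{ for all }i\}=Nd+\sigma .
\]
If $\sigma\notin\bZ$, then $Y$ is not a countable union of points and translates of subtori.
\end{theorem}

The case $K=\bQ$ covers the scalar action on $\bT^k$ of the semigroup generated by $2$ and $3$, or by any $r\geq2$ multiplicatively independent positive integers. The theorem also applies to Cartan actions of any rank. For these the global dimension is nevertheless an integer.

\begin{theorem}\label{cartan}
Let $T$ carry a Cartan action of rank $r\geq2$, let $k\geq1$, and let $Y\subset T^k$ be non-empty, closed and $\bZ^r$-invariant. Then the Hausdorff and box dimensions of $Y$ both equal the largest dimension of a subtorus that has a translate inside $Y$.
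\end{theorem}

We make no attempt to minimize $D$ or $k$. The results concern closed sets only, and do not bear on Furstenberg's conjecture about invariant measures.

\subsection{Transient sets}

Our examples are built from the following sets.

\begin{definition}\label{transient}
A non-empty compact set $E\subset\bfX$ is {\bf transient} if
\[
\sup_{x\in E}\delta(\zeta^\bfn.x)\to0\quad\text{as }|\bfn|\to\infty,\ \bfn\in\bZ^r .
\]
\end{definition}

If $E$ is transient, then $Z\cup\bigcup_\bfn\zeta^\bfn.E$ is closed and invariant. The idea of covering the acting group by regions on which one coordinate or another is close to $0$ comes from the examples in \cite{MP99,Mau10,LW12}. We add two ingredients.

The first is a gluing construction (Section \ref{gluing}). After adjoining finitely many blocks, it places any transient set inside the orbit closure of a recurrent point. Outside $Z$, it adds only the orbit of that set and a set of dimension zero.

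The second is that a transient set can be larger than $Z$ (Section \ref{large}). When one Lyapunov functional of a block dominates the others, a point can be forced close to $0$ on large regions of $\bZ^r$ by constraining a single real coordinate. This costs one dimension, whereas $\pi(Z)$ has codimension $d$. In the expanding case we alternate constraints along geometrically growing scales. Das and Simmons \cite{DS17} used an alternation of this kind to produce a dimension gap for self-affine sponges.

\section{Prescribing an orbit on balls}\label{prescribe}

In this section $X$ is a single block. We write $\cB(p,\rho)$ for the closed ball in $\bR^r$ with center $p$ and radius $\rho$. We say that $z$ {\bf $\epsilon$-shadows} $y$ on $\Omega\subset\bR^r$ if $\|\zeta^\bfn.(z-y)\|\leq\epsilon$ for all $\bfn\in\Omega\cap\bZ^r$.

\subsection{Corrections along one leaf}

The first lemma is classical.

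\begin{lemma}\label{box}
There is a constant $C$ such that, whenever $\prod_{v\in S}\rho_v^{d_v}\geq C$, the box $\{u\in K_S:|u_v|_v\leq\rho_v,\ \forall v\}$ projects onto $X$.
\end{lemma}

\begin{proof}
Choose $R_0$ so that $W=\{|u|\leq R_0\}$ projects onto $X$. If $C$ is large, the box with radii $\rho_v/(2R_0)$ has Haar measure greater than the covolume of $\cO_S$. It then contains two distinct points that are congruent modulo $\cO_S$. Their difference $\xi\in\cO_S\setminus\{0\}$ satisfies $|\xi|_v\leq\rho_v/R_0$ for all $v\in S$. Now $K_S=\xi(\cO_S+W)\subset\cO_S+\xi W$, and $\xi W$ lies in the given box.
\end{proof}

For $v\in S$ define
\begin{equation}\label{Mv}
M_v=\frac1{d_v}\sum_{w\in S}d_w\|\lambda_w\| ,
\end{equation}
and note that $M_v\geq\|\lambda_v\|$.

\begin{lemma}\label{correct}
Suppose $\lambda_v\neq0$ and $\rho$ is sufficiently large. Then for all $p\in\bR^r$ and $x,y\in X$ there is $t\in K_v$ such that $x+t$ $\rho^{-1}$-shadows $y$ on $\cB(p,\rho)$, and
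\begin{equation}\label{tsize}
|\zeta^\bfn t|_v\leq\exp\big(M_v\rho+\lambda_v(\bfn-p)\big),\qquad\forall\bfn\in\bZ^r .
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho_v=e^{M_v\rho-\lambda_v(p)}$, and put $\rho_w=\rho^{-1}e^{-\lambda_w(p)-\|\lambda_w\|\rho}$ for $w\neq v$. By \eqref{product} and \eqref{Mv},
\[
\prod_{w\in S}\rho_w^{d_w}=\rho^{-\sum_{w\neq v}d_w}\,e^{d_v\|\lambda_v\|\rho},
\]
which tends to infinity with $\rho$. By Lemma \ref{box}, $y-x$ has a lift $u$ with $|u_w|_w\leq\rho_w$ for all $w$. Take $t=u_v$, so that \eqref{tsize} holds. Then $y-x-t$ has a lift whose coordinates are $0$ at $v$ and $u_w$ at $w\neq v$. For $\bfn\in\cB(p,\rho)$ and $w\neq v$ we have $|\zeta^\bfn u_w|_w\leq\rho^{-1}$.
\end{proof}

In particular, $K_v$ is dense in $X$ whenever $\lambda_v\neq0$.

\subsection{Three balls}

Call $\bfc\in\bZ^r$ {\bf regular} for $X$ if $\lambda_v(\bfc)\neq0$ for every $v$ with $\lambda_v\neq0$. The next lemma is a form of the specification property.

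\begin{lemma}\label{three}
Let $\bfc$ be regular, let $p\in\bR^r\setminus\{0,\bfc\}$, and write $(p_1,p_2,p_3)=(0,\bfc,p)$. There is $\theta>0$ with the following property. For every $\epsilon>0$, all sufficiently large $R$, and all $y_1,y_2,y_3\in X$, some $z\in X$ $\epsilon$-shadows $y_l$ on $\cB(Rp_l,\theta R)$ for $l=1,2,3$.
\end{lemma}

\begin{proof}
We claim that some $\lambda_v$ attains its maximum over $\{0,\bfc,p\}$ at exactly one point. If not, regularity forces $\lambda_v(p)=\max(0,\lambda_v(\bfc))$ for every $v$. Summing with weights $d_v$, we get $0$ on the left by \eqref{product} and a positive number on the right by \eqref{kappa}. This proves the claim.

Renumber the pairs $(p_l,y_l)$ so that this maximum is attained at $p_3$. By \eqref{kappa} there is also $w$ with $\lambda_w(p_2-p_1)>0$. Let $\gamma>0$ be the least of
\[
\lambda_w(p_2-p_1),\qquad\lambda_v(p_3-p_1),\qquad\lambda_v(p_3-p_2),
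\]
and put $\theta=\gamma/(4\max(M_v,M_w))$.

Apply Lemma \ref{correct} twice with $\rho=\theta R$. First choose $t\in K_w$ so that $y_1+t$ shadows $y_2$ on $\cB(Rp_2,\theta R)$. Then choose $t'\in K_v$ so that $z=y_1+t+t'$ shadows $y_3$ on $\cB(Rp_3,\theta R)$. For $\bfn\in\cB(Rp_1,\theta R)$, \eqref{tsize} gives
\[
|\zeta^\bfn t|_w\leq\exp(2M_w\theta R-\gamma R)\leq e^{-\gamma R/2}.
\]
The same bound holds for $\zeta^\bfn t'$ on the first two balls. Hence on each ball the error is at most $(\theta R)^{-1}+2e^{-\gamma R/2}$.
\end{proof}

\section{Orbit closures that contain a transient set}\label{gluing}

This section proves the following proposition.

\begin{proposition}\label{embed}
Let $\bfX$ be a product of blocks and let $X_*$ be a block. There is $N\geq1$ such that the following holds in $\bfX^+=\bfX\times X_*^N$. Let $E\subset\bfX$ be transient, and put
\[
E^+=E\times X_*^N,\qquad F=Z^+\cup\bigcup_{\bfn\in\bZ^r}\zeta^\bfn.E^+,
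\]
where $Z^+$ is the set of points of $\bfX^+$ with a vanishing coordinate. Then there is a recurrent point $x\in\bfX^+$ whose orbit closure $Y$ contains $E^+$ and satisfies $\dim(Y\setminus F)=0$.
\end{proposition}

Throughout the section $\delta$ denotes the distance to $Z^+$.

\subsection{The additional coordinates}

Choose $\bfc\in\bZ^r$ with positive entries that is regular for $X_*$ and for every block of $\bfX$. Choose $\theta_0\in(0,1]$ so that Lemma \ref{three} holds for all these blocks with $p=-\bfc$ and $\theta=\theta_0$. We shall use $\theta_0$ only for the two balls centered at $0$ and $R\bfc$.

Let $S_*$ be the set of places of $X_*$ with $\lambda_v\neq0$. Let $\kappa$ be the constant \eqref{kappa} of $X_*$, and put
\[
M=\max_{v\in S_*}M_v,\qquad L=|\bfc|+\theta_0,\qquad L'=(ML+1)/\kappa .
\]
The set
\[
P=\{p\in\bR^r:\ |p|\leq L',\ |p|\geq\theta_0,\ |p-\bfc|\geq\theta_0\}
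\]
is compact and avoids $0$ and $\bfc$. It is therefore covered by finitely many balls $\cB(p_k,\theta_k)$, $1\leq k\leq N'$, where $p_k\in P$ and $\theta_k$ is given by Lemma \ref{three} for $X_*$ and $p=p_k$. Put
\[
\theta=\min(\theta_0,\theta_1,\dots,\theta_{N'}),\qquad N=|S_*|+N' .
\]

The coordinates of $\bfX^+$ are now of three kinds: those of $\bfX$, one {\bf leaf coordinate} for each $v\in S_*$, and one {\bf screening coordinate} for each $k\leq N'$. Let $\delta'(x)$ be the least norm of a coordinate of $x$ of the first two kinds, so that $\delta\leq\delta'$.

\begin{definition}
A point $x\in\bfX^+$ is {\bf tame} if $\delta'(\zeta^\bfn.x)\to0$ as $|\bfn|\to\infty$.
\end{definition}

Every point of $E^+$ is tame. Also $E^+$ is transient in $\bfX^+$, so $F$ is closed.

\subsection{Gluing two tame points}

\begin{lemma}\label{glue}
Let $x,y\in\bfX^+$ be tame and let $\epsilon>0$. For every sufficiently large integer $R$ there is a tame point $z$ such that:
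\begin{enumerate}
\item[(i)] $z$ $\epsilon$-shadows $x$ on $\cB(0,\theta R)$;
\item[(ii)] $z$ $\epsilon$-shadows $\zeta^{-R\bfc}.y$ on $\cB(R\bfc,\theta R)$;
\item[(iii)] $\delta(\zeta^\bfn.z)\leq\epsilon$ for all $\bfn\in\bZ^r$ outside these two balls.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y'=\zeta^{-R\bfc}.y$. We define $z$ one coordinate at a time.

For each coordinate $i$ of the first two kinds, Lemma \ref{three} gives $z_i$ that $\frac\epsilon4$-shadows $x_i$ on $\cB(0,\theta_0R)$ and $y'_i$ on $\cB(R\bfc,\theta_0R)$.

We then modify the leaf coordinates. For $v\in S_*$, apply Lemma \ref{correct} to the points $0$ and $z_v$, with $p=0$ and $\rho=LR$. For large $R$ this gives $t_v\in K_v$ that $\frac\epsilon4$-shadows $z_v$ on $\cB(0,LR)$, a ball containing the previous two. Replace $z_v$ by $t_v$. By \eqref{tsize} and \eqref{kappa},
\begin{equation}\label{far}
\delta'(\zeta^\bfn.z)\leq\exp(MLR-\kappa|\bfn|),\qquad\forall\bfn\in\bZ^r .
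\end{equation}
In particular $z$ is tame, whatever its screening coordinates are.

For the $k$-th screening coordinate, Lemma \ref{three} gives $z_k$ that $\epsilon$-shadows $x_k$, $y'_k$ and $0$ on the balls of radius $\theta_kR$ centered at $0$, $R\bfc$ and $Rp_k$ respectively. Now (i) and (ii) hold. For (iii), let $\bfn$ lie outside the two balls of radius $\theta R$.

\smallskip
{\noindent\bf Case 1.} $|\bfn|\leq\theta_0R$. Then $\delta'(\zeta^\bfn.z)\leq\delta'(\zeta^\bfn.x)+\frac\epsilon2$. Since $x$ is tame and $|\bfn|>\theta R$, this is at most $\epsilon$ for large $R$.

\smallskip
{\noindent\bf Case 2.} $|\bfn-R\bfc|\leq\theta_0R$. The same argument applies, with $\zeta^{\bfn-R\bfc}.y$ in place of $\zeta^\bfn.x$.

\smallskip
{\noindent\bf Case 3.} $\bfn/R\in P$. Then $\bfn\in\cB(Rp_k,\theta_kR)$ for some $k$, so $\|\zeta^\bfn.z_k\|\leq\epsilon$.

\smallskip
{\noindent\bf Case 4.} $|\bfn|>L'R$. Then \eqref{far} gives $\delta(\zeta^\bfn.z)\leq e^{-R}$, which is at most $\epsilon$ for large $R$.

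\smallskip
These cases are exhaustive.
\end{proof}

\subsection{The limit point}

\begin{proof}[Proof of Proposition \ref{embed}]
Choose points $a_1,a_3,a_5,\dots$ of $E^+$ such that every point of $E^+$ is the limit of a subsequence. Subscripts in this proof number points of $\bfX^+$, not coordinates.

\smallskip
{\noindent\bf Step 1.} We construct tame points $x_1,x_2,\dots$. Start with $x_1\in E^+$ and $\epsilon_0=1$. Given $x_j$, the number
\[
\nu_j=2+\#\{\bfn\in\bZ^r:\delta(\zeta^\bfn.x_j)>1/j\}
\]
is finite. Put $\epsilon_j=\min(\epsilon_{j-1}/2,\ \nu_j^{-j})$. Let $y_j=x_j$ for even $j$, and $y_j=a_j$ for odd $j$. Let $x_{j+1}$ be given by Lemma \ref{glue} for $x_j,y_j,\epsilon_j$ and an integer $R_j$. We take $R_j$ so large that $\theta R_j\geq j$ and $\theta R_j\geq R_i|\bfc|$ for all $i<j$.

By (i), $x_j$ converges to a point $x$. Moreover $R_j\bfc\in\cB(0,\theta R_l)$ for every $l>j$. So (i) and (ii) give
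\[
\|\zeta^{R_j\bfc}.x-y_j\|\leq\sum_{l\geq j}\epsilon_l\leq2\epsilon_j .
\]
The even indices show that $x$ is recurrent. The odd indices show that its orbit closure $Y$ contains $E^+$.

\smallskip
{\noindent\bf Step 2.} Let $F_j$ be the union of $F$ and the $\bZ^r$-orbit of $x_j$. It is closed because $x_j$ is tame, and it contains the orbit of $y_j$. By (i)--(iii), every point of $F_{j+1}$ is within $\epsilon_j$ of $F_j$. Hence every point of $F_l$, $l\geq j$, is within $2\epsilon_j$ of $F_j$. Since $\zeta^\bfn.x=\lim_l\zeta^\bfn.x_l$ for each $\bfn$, it follows that
\begin{equation}\label{near}
\dist(y,F_j)\leq2\epsilon_j,\qquad\forall y\in Y,\ \forall j .
\end{equation}

\smallskip
{\noindent\bf Step 3.} Fix $\eta>0$ and let $Y_\eta=\{y\in Y:\dist(y,F)>\eta\}$. Suppose $j$ is so large that $2\epsilon_j+1/j<\eta$. By \eqref{near}, each $y\in Y_\eta$ is within $2\epsilon_j$ of some $\zeta^\bfn.x_j$. As $Z^+\subset F$, this point satisfies $\delta(\zeta^\bfn.x_j)>\eta-2\epsilon_j>1/j$. So $Y_\eta$ is covered by $\nu_j$ sets of diameter at most $4\nu_j^{-j}$. Because $\nu_j\geq2$, we have $\nu_j(4\nu_j^{-j})^s\to0$ for every $s>0$. Thus $\dim Y_\eta=0$. Finally, $Y\setminus F$ is a countable union of such sets.
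\end{proof}

\begin{corollary}\label{dimension}
In Proposition \ref{embed}, let $T_*$ be the torus of $X_*$ and put $s=\dim\pi(E)+N\dim T_*$. Then $\pi(x)$ is recurrent and its $\bN^r$-orbit closure is $\pi(Y)$. Moreover:
\begin{enumerate}
\item[(i)] if $s\geq\dim\pi(Z^+)$, then $\dim\pi(Y)=s$;
\item[(ii)] if $\pi(E)\cap\pi(Z)=\emptyset$, then $\dim\big(\pi(Y)\setminus\pi(Z^+)\big)=s$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion holds because $\pi$ is continuous and $\bN^r$-equivariant, and $Y$ is the $\bN^r$-orbit closure of $x$.

The set $\pi(E^+)=\pi(E)\times T_*^N$ has dimension $s$. Given $\bfn\in\bZ^r$, choose $\bfm\in\bN^r$ with $\bfm+\bfn\in\bN^r$. Then $\zeta^\bfm.\pi(\zeta^\bfn.E^+)=\zeta^{\bfm+\bfn}.\pi(E^+)$. Linear covering maps of a torus preserve Hausdorff dimension, so $\dim\pi(\zeta^\bfn.E^+)=s$. Also $\dim\pi(Y\setminus F)=0$, since $\pi$ is Lipschitz. Therefore
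\[
\dim\big(\pi(Y)\setminus\pi(Z^+)\big)\leq s\leq\dim\pi(Y),
\]
which gives (i). Under the hypothesis of (ii), the set $\pi(Y)\setminus\pi(Z^+)$ contains $\pi(E)\times(T_*\setminus\{0\})^N$, which has dimension $s$.
\end{proof}

\section{Transient sets of large dimension}\label{large}

\subsection{Units with one dominant conjugate}

\begin{proposition}\label{cones}
Let $d\geq r+1$ and let $K$ be totally real of degree $d$. There are blocks $X_0,\dots,X_r$, defined by units of $K$ and having no vanishing Lyapunov functional, whose product contains transient sets of every dimension in $[0,(r+1)(d-1)]$.
\end{proposition}

\begin{proof}
Define linear forms on $\bR^r$ by $\psi_i(p)=p_i$ for $1\leq i\leq r$, and $\psi_0(p)=-p_1-\dots-p_r$. There is $\kappa_0\in(0,1]$ with $\min_i\psi_i(p)\leq-\kappa_0|p|$ for all $p$.

Number the places of $K$ from $1$ to $d$. By Dirichlet's theorem, the logarithmic images of the units form a lattice in the hyperplane $H\subset\bR^d$ on which the coordinates sum to zero. For each $i$ consider the linear map
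\[
\bR^r\to H,\qquad p\mapsto\big(\psi_i(p),\dots,\psi_i(p),-(d-1)\psi_i(p)\big).
\]
Since $r\leq\dim H$, it can be approximated by an injective linear map. Multiply that map by a large number $Q$, and move the images of the basis vectors to nearby lattice points. This yields $r$ multiplicatively independent units, and hence a block $X_i$, whose functionals satisfy
\begin{equation}\label{parallel}
\|Q^{-1}\lambda_{i,v}-\psi_i\|\leq\kappa_0/2,\qquad 1\leq v\leq d-1 .
\end{equation}
We use the same $Q$ for all $i$. As $\|\psi_i\|\geq1$, neither these functionals nor $\lambda_{i,d}=-\sum_{v<d}\lambda_{i,v}$ vanish.

Let $V_i=\prod_{v<d}K_v$, viewed inside the universal cover of $X_i$, and let $V=V_0\times\dots\times V_r$. For each $\bfn$ there is $i$ with $\psi_i(\bfn)\leq-\kappa_0|\bfn|$. By \eqref{parallel}, $\zeta^\bfn$ contracts $V_i$ by a factor of at most $e^{-Q\kappa_0|\bfn|/2}$. So every non-empty compact subset of $V$ has transient image in $X_0\times\dots\times X_r$. The covering map preserves dimension, and $\dim V=(r+1)(d-1)$.
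\end{proof}

\subsection{Corrections at all dyadic scales}

The set $V$ above lies in stable directions. An expanding map has none on the torus, so we need a different construction.

\begin{lemma}\label{dyadic}
Let $X$ be a block, and suppose $v\in S$, $p\in\bR^r$ and $\theta>0$ satisfy $3M_v\theta<\lambda_v(p)$. There are a compact set $E\subset X$, an integer $j_0$, and numbers $\eta_j\to0$ such that:
\begin{enumerate}
\item[(i)] every point of $E$ $\eta_j$-shadows $0$ on $\cB(2^jp,2^j\theta)$, for all $j\geq j_0$;
\item[(ii)] $E+\{t\in K_v:|t|_v\leq1\}=X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=\lambda_v(p)-3M_v\theta>0$ and
\[
\eta_j=(2^j\theta)^{-1}+\sum_{l>j}e^{-\gamma2^{l-1}}.
\]
Take $j_0$ so large that Lemma \ref{correct} applies to all $\rho\geq2^{j_0}\theta$, and that $\sum_{j\geq j_0}e^{-\gamma2^j}\leq1$. Let $E$ be the set of all points satisfying (i). It is closed.

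Let $x\in X$. Using Lemma \ref{correct}, choose $t_{j_0},t_{j_0+1},\dots\in K_v$ in turn so that $x+t_{j_0}+\dots+t_j$ $(2^j\theta)^{-1}$-shadows $0$ on $\cB(2^jp,2^j\theta)$. By \eqref{tsize} with $\bfn=0$, we have $|t_j|_v\leq e^{-\gamma2^j}$. Hence $t=\sum_jt_j$ converges and $|t|_v\leq1$. If $l>j$ and $\bfn\in\cB(2^jp,2^j\theta)$, then
\[
\log|\zeta^\bfn t_l|_v\leq2^l\big(M_v\theta-\lambda_v(p)\big)+2^{l-1}\big(\lambda_v(p)+M_v\theta\big)=-\gamma2^{l-1}.
\]
Therefore $x+t\in E$, which proves (ii).
\end{proof}

\subsection{An expanding pair}

Now let $r=2$. Let $\Omega=\{p\in\bR^2:1\leq|p|\leq2\}$, and let $\Omega^+$ be its intersection with the closed positive quadrant. Fix a covering of $\Omega^+$ by $k_0$ open discs of radius $\frac1{13}$ with centers in $\Omega^+$. The number $k_0$ is an absolute constant. This is what will allow us to take the degree larger than $k_0$.

\begin{proposition}\label{pisot}
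Let $d\geq3$ be odd. There is a block $X$ of degree $d$ such that all conjugates of $\zeta_1$ and $\zeta_2$ have modulus greater than $1$, the norms of $\zeta_1$ and $\zeta_2$ are coprime, and some power $X^m$ contains a transient set $E$ with
\[
\dim\pi(E)\geq md-k_0 .
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} For an integer $a\geq3$ let $f(z)=z^d-az^{d-1}-1$. By Rouch\'e's theorem, $f$ has $d-1$ roots in the open unit disc. The remaining root $\alpha$ lies in $(a,a+1)$. Since $f(0)=-1$, no non-constant monic integer factor of $f$ has all its roots in the open disc. So $f$ is irreducible. Put
\[
K=\bQ(\alpha),\qquad\zeta_1=\alpha+2,\qquad\zeta_2=\alpha+3 .
\]
Let $v_1$ be the real place given by $\alpha$. At the other archimedean places, both $\zeta_1$ and $\zeta_2$ have modulus in $(1,4)$. Their norms are
\[
N_1=2^{d-1}(a+2)+1,\qquad N_2=3^{d-1}(a+3)+1 .
\]
The positive integer $u=2^{d-1}N_2-3^{d-1}N_1=6^{d-1}+2^{d-1}-3^{d-1}$ does not depend on $a$. We take $a\equiv-2\pmod u$. Then $N_1\equiv1\pmod u$, so $N_1$ and $N_2$ are coprime. In particular $\zeta_1,\zeta_2$ are multiplicatively independent, and they define a block $X$.

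\smallskip
{\noindent\bf Step 2.} Each finite $w\in S$ divides exactly one $\zeta_i$, and then $\lambda_w(p)=p_i\log|\zeta_i|_w$. The finite places therefore contribute $\log N_1+\log N_2$ to the sum \eqref{Mv}. As $a\to\infty$ with $d$ fixed, we get
\[
M_{v_1}=(2+\sqrt2)\log a+O_d(1).
\]
Fix $a$ so large that $M_{v_1}\leq4\log a$. For $p\in\Omega^+$ we have $\lambda_{v_1}(p)\geq(p_1+p_2)\log a\geq\log a$. So Lemma \ref{dyadic} applies to each of the $k_0$ discs, with $v=v_1$ and $\theta=\frac1{13}$.

\smallskip
{\noindent\bf Step 3.} The part of $\Omega$ not covered by these discs is compact, and each of its points $p$ has a negative coordinate $p_i$. For a finite place $w$ dividing $\zeta_i$ we then have $\lambda_w(p)>0$. So this part is covered by finitely many discs, to each of which Lemma \ref{dyadic} applies with a finite place.

We now have $m$ discs covering $\Omega$, and corresponding sets $E_1,\dots,E_m\subset X$, the first $k_0$ of which come from $v_1$. Every $\bfn\neq0$ lies in the dilate by $2^j$ of one of the discs, where $2^j\leq|\bfn|\leq2^{j+1}$. By Lemma \ref{dyadic}(i), the set $E=E_1\times\dots\times E_m$ is transient.

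Since $\pi$ kills $\cO_w$ for finite $w$, Lemma \ref{dyadic}(ii) gives $\pi(E_k)=T$ for $k>k_0$. For $k\leq k_0$ it gives $\pi(E_k)+[-1,1]=T$, where the interval lies in $K_{v_1}=\bR$. Thus $T^m$ is a Lipschitz image of $\pi(E)\times[-1,1]^{k_0}$, and $md\leq\dim\pi(E)+k_0$.
\end{proof}

\section{Proof of the main results}

\subsection{Sets of fractional dimension}

\begin{proof}[Proof of Theorem \ref{anosov}]
Let $K$ be a totally real field of degree $d$, and let $\bfX=X_0\times\dots\times X_r$ be given by Proposition \ref{cones}. Apply Proposition \ref{embed} with $X_*=X_0$. All the blocks are tori, so $\bfX^+\cong\bT^D$ with $D=(r+1+N)d$, and $\pi$ is the identity.

No Lyapunov functional vanishes, so any $\bfn$ outside finitely many hyperplanes acts hyperbolically. For $\bfn\neq0$, the unit $\zeta^\bfn$ of any block has infinite order. It is therefore irrational, and it generates $K$ because $d$ is prime. With Remark \ref{norankone} this proves (1).

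Let $s\in[D-d,D-r-1]$. Then $s-Nd\in[rd,(r+1)(d-1)]$, so there is a transient set $E\subset\bfX$ of dimension $s-Nd$. As $\dim Z^+=D-d\leq s$, part (2) follows from Corollary \ref{dimension}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{expanding}]
Fix an odd $d>\max(k_0,2)$, and take $X$, $m$ and $E$ from Proposition \ref{pisot}. Apply Proposition \ref{embed} with $\bfX=X^m$ and $X_*=X$. Put $D=(m+N)d$, and let $A$ and $B$ be the matrices of $\zeta_1$ and $\zeta_2$ on $T^{m+N}\cong\bT^D$. They are expanding and diagonalizable over $\mathbb C$, and their determinants are powers of the coprime norms of $\zeta_1$ and $\zeta_2$. With Remark \ref{norankone} this proves (1).

Let $J=[D-d,D-d+1]$ and $s\in J$. Then
\[
0\leq s-Nd\leq md-d+1\leq md-k_0\leq\dim\pi(E).
\]
So there is a non-empty compact $C\subset\pi(E)$ of dimension $s-Nd$. The set $E\cap\pi^{-1}(C)$ is transient and projects onto $C$. Since $\dim\pi(Z^+)=D-d$, Corollary \ref{dimension}(i) applied to this set gives (2).
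\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $X$ be the given block and let $S'=\{v\in S:\lambda_v\neq0\}$. For $v\in S'$ the leaf $K_v$ is dense in $X$, so it contains some $t_v$ with $\pi(t_v)\neq0$. Let $C\subset T\setminus\{0\}$ be a non-empty compact set of dimension $\sigma$. In $\bfX=X^{S'}\times X$ put
\[
E=\{(t_v)_{v\in S'}\}\times\pi^{-1}(C).
\]
By \eqref{kappa}, $E$ is transient. Moreover $\dim\pi(E)=\sigma$ and $\pi(E)\cap\pi(Z)=\emptyset$. Corollary \ref{dimension}(ii) with $X_*=X$ gives the dimension formula, with $k=|S'|+1+N$. Neither $k$ nor $N$ depends on $\sigma$.

Suppose the orbit closure is a countable union of points and translates of subtori. Removing the closed set $\pi(Z^+)$ leaves a countable union of relatively open subsets of such translates. Its dimension is an integer, so $\sigma\in\bZ$.
\end{proof}

\subsection{Powers of Cartan actions}

As in \cite{MP99}, the positive result combines entropy with measure rigidity. We use the following part of a theorem of Einsiedler and Lindenstrauss.

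\begin{theorem}[{\cite[Theorem 1.3]{EL22}}]\label{EL}
Let $\bZ^r$, $r\geq2$, act by automorphisms on a torus $\bfT$ without virtually cyclic factors, and let $\mu$ be an invariant and ergodic probability measure. Then there are a subgroup $\Lambda\leq\bZ^r$ of finite index and a decomposition $\mu=\frac1q(\mu_1+\dots+\mu_q)$ into $\Lambda$-invariant probability measures with the following property. Each $\mu_j$ is invariant under translation by a closed $\Lambda$-invariant subgroup $G_j$, and its image on $\bfT/G_j$ has zero entropy for every element of $\Lambda$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{cartan}]
Let $g$ be the largest dimension of a subtorus with a translate inside $Y$. Clearly $\dim Y\geq g$. It suffices to show that the upper box dimension of $Y$ is at most $g$.

Since the action is Cartan, $(\lambda_v)_{v\in S}$ maps $\bR^r$ onto the hyperplane defined by \eqref{product}. So for each $v\in S$ there is $\bfn_v\in\bZ^r$ with $\lambda_v(\bfn_v)>0$ and $\lambda_w(\bfn_v)<0$ for all $w\neq v$. Write $\phi_v=\zeta^{\bfn_v}$ and $\ell_v=\lambda_v(\bfn_v)$.

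\smallskip
{\noindent\bf Step 1.} We claim that
\begin{equation}\label{entropy}
\htop(\phi_v|_Y)\leq\frac gd\,d_v\ell_v .
\end{equation}
The automorphism $\phi_v$ is hyperbolic, hence expansive. So its measures of maximal entropy on $Y$ form a non-empty compact convex set, which is preserved by $\bZ^r$. By the Markov--Kakutani theorem some of them are $\bZ^r$-invariant. As entropy is affine, these form a closed face of the simplex of $\bZ^r$-invariant measures on $Y$. An extreme point $\mu$ of this face is ergodic for $\bZ^r$.

By Remark \ref{norankone}, Theorem \ref{EL} applies to $\mu$. The support of $\mu_j$ lies in $Y$ and is a union of cosets of $G_j$, so $\dim G_j\leq g$. Choose $b\geq1$ with $b\bfn_v\in\Lambda$. The relative variational principle \cite{LeW77}, applied to $T^k\to T^k/G_j$, gives
\[
h_{\mu_j}(\phi_v^b)\leq\htop(\phi_v^b|_{G_j}).
\]
On any invariant rational subspace of $K^k$, the characteristic polynomial of $\phi_v^b$ is a power of its minimal polynomial. So the entropy of $\phi_v^b$ on an invariant closed subgroup is proportional to the dimension of that subgroup. On $T$ itself it equals $bd_v\ell_v$. Hence $h_{\mu_j}(\phi_v^b)\leq\frac gd\,bd_v\ell_v$ for each $j$, and \eqref{entropy} follows.

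\smallskip
{\noindent\bf Step 2.} Choose $\epsilon>0$ so that $(1+\max_ve^{\ell_v})\epsilon$ is less than the norm of every non-zero element of $\cO_K^k$. Fix $\eta>0$. For large $t$ put $n_v=1+\lceil t/\ell_v\rceil$. By \eqref{entropy}, $Y$ has a cover $\mathcal U_v$ by at most
\[
\exp\Big(n_v\Big(\frac gd\,d_v\ell_v+\eta\Big)\Big)
\]
sets $U$ such that $\phi_v^i(U)$ has diameter at most $\epsilon$ for all $0\leq i<n_v$.

Let $y,y'$ lie in one member of $\mathcal U_v$, and let $u\in K_\infty^k$ be the unique lift of $y-y'$ with $|u|\leq\epsilon$. By the choice of $\epsilon$ and induction on $i$, we have $|\phi_v^iu|\leq\epsilon$ for all $i<n_v$. So the component of $u$ in $K_v^k$ has norm at most $\epsilon e^{-t}$.

Every member of the common refinement of the covers $\mathcal U_v$, $v\in S$, therefore has diameter at most $\epsilon e^{-t}$. Since $\sum_vd_v=d$, the refinement has at most $\exp(gt+O(\eta t)+O(1))$ members. Letting $t\to\infty$ and then $\eta\to0$ completes the proof.
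\end{proof}

\end{document}
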